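\documentclass[11pt]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[letterpaper,textwidth=6.2in,textheight=8.6in,centering]{geometry}
\usepackage[hidelinks]{hyperref}
\allowdisplaybreaks[1]
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathcal E}
\newcommand{\NN}{\mathsf N}
\newcommand{\an}{\mathrm{an}}
\newcommand{\pt}{\mathrm{pt}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[The $p$-adic restriction conjecture]
{The $p$-adic Restriction Conjecture,\\
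A Local Index Theorem and Paraboloids Modulo $N$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $n\geq2$, and let $Q$ be a nondegenerate quadratic form in $n-1$
variables over $\Q_p$. We prove that the Fourier extension operator of
the graph of $Q$ maps $L^q(\Z_p^{n-1})$ to $L^q(\Q_p^n)$ in the optimal
range $q>2n/(n-1)$. We also prove the restriction conjecture of Hickman
and Wright for the paraboloid in $(\Z/N\Z)^n$, for every $n$ and every
$N$. Both results follow from a weighted $L^2$ inequality for the
torsion points of a hypersurface in a torus, combined with Arsovski's
polynomial method. The difference between the two sides of this
inequality is a local self-intersection number on a tower of cyclic
covers. We determine its sign by proving a local Hodge index theorem in
the middle dimension.
\end{abstract}

\maketitle

\section{Introduction and main results}

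This article concerns Fourier restriction for paraboloids over $\Q_p$
and over the rings $\Z/N\Z$. We first state the $p$-adic extension
theorem, and then its counterpart for an arbitrary modulus. After that
we state the weighted inequality from which both are deduced.

The Kakeya problem over these rings is well understood. Arsovski
\cite{Ars} proved the $p$-adic Kakeya conjecture, and Dhar
\cite{DharSet,DharMax} proved set and maximal estimates modulo $N$.
Lou \cite{Lou} used Dhar's set estimate to obtain sharp results for
curved Kakeya sets and for polynomial projections. A principal reason
for studying such questions is their role in the theory of oscillatory
integrals. Hickman and Wright \cite[Section~3]{HW} formulated the
restriction conjecture modulo $N$ and showed that it implies a Kakeya
maximal inequality. Kakeya estimates do not control the interference
between wave packets, however, and the restriction conjecture has
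remained open. We prove it in all dimensions.

Throughout, $p$ is a prime, $|p|=p^{-1}$, $n\geq2$, and $d=n-1$. Haar
measure gives mass one to $\Z_p$, and $\chi$ is a complex character of
$\Q_p$ with kernel $\Z_p$. The exponent conjugate to $s$ is $s'$.

\subsection*{Restriction over $\Q_p$ and modulo $N$}
For a quadratic form $Q$ on $\Q_p^d$, define
\[
 \E f(t,x)=\int_{\Z_p^d}\chi\bigl(x\cdot\xi+tQ(\xi)\bigr)f(\xi)\,d\xi,
 \qquad (t,x)\in\Q_p\times\Q_p^d.
\]

\begin{theorem}[Restriction over $\Q_p$]\label{thm:padic}
Let $Q$ be nondegenerate, let $1<s\leq\infty$, and suppose that
\[
 q>\frac{2n}{n-1},\qquad q>\frac{n+1}{n-1}\,s'.
\]
Then $\|\E f\|_{L^q(\Q_p^n)}\leq C\|f\|_{L^s(\Z_p^d)}$. In particular,
this holds whenever $s=q>2n/(n-1)$. For
$Q=\xi_1^2+\dots+\xi_d^2$, the constant depends only on $n,q,s$, and
not on $p$.
\end{theorem}

The range is optimal apart from the line $q=(n+1)s'/(n-1)$, which we do
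not treat; see Remark~\ref{rem:sharp}. Our second result is the
conjecture stated for odd $N$ in \cite[Section~3]{HW}.

\begin{theorem}[The Hickman--Wright conjecture]\label{thm:modN}
Let $q=2n/(n-1)$ and $\varepsilon>0$. For every $N\geq1$ and every
$f:(\Z/N\Z)^d\to\mathbb C$,
\[
 \Biggl(\sum_{(t,x)\in(\Z/N\Z)^n}
 \biggl|\frac1{N^d}\sum_{\xi}f(\xi)
 e^{2\pi i(x\cdot\xi+t\,\xi\cdot\xi)/N}\biggr|^q\Biggr)^{1/q}
 \leq C_{n,\varepsilon}N^\varepsilon
 \biggl(\frac1{N^d}\sum_\xi|f(\xi)|^q\biggr)^{1/q}.
\]
\end{theorem}

Hickman and Wright treated the case $n=2$, and in all dimensions they
proved the Stein--Tomas estimate, with exponent $2(n+1)/(n-1)$. For
prime $N$, the problem belongs to the finite-field theory of
Mockenhaupt and Tao \cite{MT}. There Lewko \cite{Lew} recently reached
the exponents $q>10/3$ for $L^2$ data, when $n=3$ and $-1$ is not a
square. Over $\mathbb R$, the restriction conjecture for the sphere has
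been announced by OpenAI; see \cite{OAI} for $n=3$ and the account in
\cite{Chung} for general $n$. That work concerns positive curvature.
Every $p$-adic quadratic form in five or more variables is isotropic,
so for $n\geq6$ our surfaces contain lines, as real hyperbolic
paraboloids do.

\subsection*{A weighted estimate for algebraic hypersurfaces}
After a linear change of variables and a dilation, we may assume that
\begin{equation}\label{eq:diag}
 Q(\xi)=a_1\xi_1^2+\dots+a_d\xi_d^2,\qquad a_i\in\Z\setminus\{0\}.
\end{equation}
The function $\E f$ is defined on $(\Q_p/\Z_p)^n$. Following Arsovski,
we identify $\Q_p/\Z_p$ with the group
$\mu_{p^\infty}\subset\overline\Q_p^\times$ of roots of unity of
$p$-power order. Writing $x^\xi=\prod_ix_i^{\xi_i}$, we then have
\[
 \E f(t,x)=\int_{\Z_p^d}\chi\bigl(x^\xi t^{Q(\xi)}\bigr)f(\xi)\,d\xi,
 \qquad(t,x)\in\mu_{p^\infty}^n.
\]
Let $R$ be a power of $p$. A polynomial $F\in\Z_p[\mu_R][t,x]$ has a
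reduction $\overline F\in\F_p[t,x]$. Put
\[
 g_F(\xi)=\ord_{t=1}\overline F
 \bigl(t,t^{-2a_1\xi_1},\dots,t^{-2a_d\xi_d}\bigr)\in[0,\infty],
 \qquad\xi\in\Z_p^d,
\]
where the order is computed in $\F_p[[t-1]]$.

\begin{theorem}[Weighted extension estimate]\label{thm:weighted}
Let $Q$ be as in \eqref{eq:diag}, and let $E\subset\mu_R^n$. Suppose
that $F\in\Z_p[\mu_R][t,x]$ vanishes to order at least three at every
point of $E$. Then, for every $f\in L^2(\Z_p^d)$,
\[
 \sum_{(t,x)\in E}|\E f(t,x)|^2
 \leq\int_{\Z_p^d}\min\{g_F(\xi),R\}\,|f(\xi)|^2\,d\xi.
\]
\end{theorem}

Arsovski's proof uses the fact that a line normal to the paraboloid at
$\xi$ contains at most $g_F(\xi)$ points of $E$.
Theorem~\ref{thm:weighted} extends this bound from lines to waves. It
is an inequality of Stein and Mizohata--Takeuchi type, with the X-ray
transform of the weight replaced by an algebraic majorant. Equality
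holds for $F=0$ and $E=\mu_R^n$ when $f$ is constant modulo $R$.

\subsection*{Proof strategy and organization}
Both sides of the weighted estimate are averages over lines against
the Wigner distribution of $f$; see \cite{BGNO} for this viewpoint over
$\mathbb R$. On the left we count the points of $E$ on a line. On the
right we count all zeros of $F$ on its analytic continuation. The
difference is an average of nonnegative integers, but the Wigner
distribution changes sign. We show that the average is nevertheless
$(-1)^d$ times the self-intersection of a compactly supported class on
a $p$-adic domain of dimension $2d$. An index theorem then gives its
sign, as in Weil's proof of the Riemann hypothesis for curves.

The index theorem is proved on the special fiber of a semistable model.
The harmonic theory used there goes back to Saito \cite{Sai} and to
Guill\'en and Navarro Aznar \cite{GN}. Bloch, Gillet and Soul\'e
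\cite{BGS} applied it to algebraic cycles, assuming Grothendieck's
standard conjectures; see also Zhang \cite{Zha}. We do not assume those
conjectures. A non-strict form of the Hodge--Riemann inequalities is
enough for us, and we derive it from the hard Lefschetz theorem. It
serves only as a tool here, and we prove it in full for lack of a
published reference.

Section~\ref{sec:pos} establishes this positivity in characteristic
$p$. Section~\ref{sec:local} proves a local B\'ezout formula and the
local index theorem; these two statements are all that is used
afterwards. Section~\ref{sec:cover} constructs the covers and proves
Theorem~\ref{thm:weighted}. Section~\ref{sec:poly} deduces
Theorems~\ref{thm:padic} and~\ref{thm:modN}.

\subsection*{AI disclosure}
This article, including its proofs, was written by an AI system.

\section{Positivity for cycles in characteristic $p$}\label{sec:pos}

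The aim of this section is Proposition~\ref{prop:ordered}, which
attaches to each smooth projective variety an algebra satisfying the
Hodge--Riemann relations. We first restrict the possible ratios of two
Lefschetz operators. We then use this restriction to order a ring of
coefficients, and finally prove a uniform norm estimate.

In this section, varieties are smooth, connected and projective over
$\overline\F_p$. We write $H^*(X)=H^*(X,\overline\Q_\ell)$ for a prime
$\ell\neq p$, with Tate twists trivialized. An \emph{algebraic class}
is a rational combination of cycle classes, and an \emph{ample class}
is the class of an ample $\Q$-divisor. We use three known theorems.
\begin{enumerate}
\item Weak Lefschetz: if $Z\subset X$ is a smooth ample divisor, then
restriction $H^j(X)\to H^j(Z)$ is bijective for $j<\dim Z$, and the
Gysin map $H^j(Z)\to H^{j+2}(X)$ is bijective for $j>\dim Z$.
\item Hard Lefschetz \cite[Th\'eor\`eme~4.1.1]{Del}: if $L$ is ample and
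$m=\dim X$, then $L^k:H^{m-k}(X)\to H^{m+k}(X)$ is bijective.
\item The K\"unneth components of the diagonal are algebraic \cite{KM}.
\end{enumerate}
A class $y\in H^{m-k}(X)$ is \emph{primitive} if $L^{k+1}y=0$.

\subsection*{Ratios of Lefschetz operators}
Let $\mathcal P$ be the set of $\lambda\in\overline\Q_\ell$ for which
there are a variety $X$, ample classes $A,B$, and a nonzero
$v\in H^{\dim X-1}(X)$ such that
\[
 A^2v=0,\qquad Bv=\lambda Av.
\]

\begin{lemma}[Exclusion of imaginary ratios]\label{lem:ratio}
No irrational element of an imaginary quadratic field belongs to
$\mathcal P$.
\end{lemma}

\begin{proof}
Hard Lefschetz gives $0\notin\mathcal P$, and $X=\PP^1$ gives
$1\in\mathcal P$. The set $\mathcal P$ is stable under inversion and
under multiplication by $\Q_{>0}$. If $\lambda\in\mathcal P$, then
$\lambda-\varepsilon\in\mathcal P$ for all small rational
$\varepsilon>0$, because $B-\varepsilon A$ is ample.

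Take data $(X_j,A_j,B_j,v_j)$ for $\lambda_j\in\mathcal P$, $j=1,2$,
and put $v=v_1\otimes v_2$. Consider ample classes $C=C_1+C_2$ on
$X_1\times X_2$, where $C_j$ is a positive rational multiple of $A_j$
or of $B_j$. Define $c=(c_1,c_2)$ by $C_jv_j=c_jA_jv_j$. For two such
classes,
\[
 CC'v=(c_1c_2'+c_1'c_2)\,A_1v_1\otimes A_2v_2,
\]
and a product of three such classes annihilates $v$. Restrict $v$ to a
smooth connected divisor $Z$ whose class is a multiple of $C$. The
degree of $v$ is $\dim Z-1$. By weak Lefschetz, $v|_Z\neq0$, and
relations in degrees above $\dim Z$ can be checked after applying the
Gysin map. Using the ample classes $C''$ and $C'$ on $Z$, we obtain
\[
 \frac{c_1c_2'+c_1'c_2}{c_1c_2''+c_1''c_2}\in\mathcal P.
\]
The denominator is nonzero by hard Lefschetz on $Z$.

The choice $c=c''=(1,1)$, $c'=(\lambda_1,\lambda_2)$ shows that
$\mathcal P$ is closed under addition. The choice $c=(\lambda_1,1)$,
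$c'=(\varepsilon\lambda_1,\lambda_2)$, $c''=(1,\varepsilon)$ gives
$(\lambda_2+\varepsilon)/(\lambda_1^{-1}+\varepsilon)\in\mathcal P$.
Given $\lambda,\lambda'\in\mathcal P$, apply this with
$\lambda_1^{-1}=\lambda^{-1}-\varepsilon$ and
$\lambda_2=\lambda'-\varepsilon$. It follows that
$\lambda\lambda'\in\mathcal P$.

Now let $\lambda$ be a nonreal element of an imaginary quadratic
subfield of $\mathbb C$. The origin lies in the convex hull of finitely
many powers of $\lambda$. These powers have rational coordinates in the
basis $1,\lambda$, so some rational convex combination of them
vanishes. If $\lambda\in\mathcal P$, this gives $0\in\mathcal P$, a
contradiction.
\end{proof}

\begin{lemma}[Exclusion of negative rational norms]\label{lem:sign}
Let $Y$ have dimension $m=2e+k$, where $e,k\geq1$, and let $L$ be
ample. Suppose that $y\in H^{2e}(Y)$ is primitive and $L^ky$ is
algebraic. Then $(-1)^e\int L^ky^2$ is not a negative rational number.
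\end{lemma}

\begin{proof}
Suppose that it is. Let $Y'=(\PP^1)^m$, with fiber classes $h_j$, and
put $L'=\sum h_j$ and $y'=\prod_{j\leq e}(h_{2j-1}-h_{2j})$. Then $y'$
is primitive and $(-1)^e\int L'^ky'^2>0$. Hence
\[
 L^ky^2=uL^m,\qquad L'^ky'^2=u'L'^m,\qquad u,u'\in\Q,\quad uu'<0.
\]
On $X=Y\times Y'$, put $H=L+L'$ and $\gamma=L^ky\otimes L'^ky'$. The
class $\gamma$ is algebraic of codimension $K=m+k$, and
$H\gamma=\gamma^2=0$. The independent classes $v_1=y\otimes1$ and
$v_2=1\otimes y'$ are annihilated by $H^{K+1}$, and
\[
 \binom Kk\gamma v_1=uH^Kv_2,\qquad \binom Kk\gamma v_2=u'H^Kv_1.
\]
Thus some nonzero combination $v$ of $v_1,v_2$ satisfies
$\gamma v=\mu H^Kv$, where $\mu^2$ is a negative rational number.

The Chern character is surjective onto the rational Chow ring, so
$c\gamma=\operatorname{ch}V_1-\operatorname{ch}V_2$ for some vector
bundles $V_1,V_2$ and some $c\in\Q^\times$. Write $V_2$ as a quotient
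of $\mathcal O(-jH)^{\oplus r}$, with kernel $V_3$. Since $H\gamma=0$,
the bundle $V=(V_1\oplus V_3)(jH)$ has Chern character $r+c\gamma$. By
adding trivial summands, we may assume that $r>K$. As $\gamma^2=0$,
the tautological class $\xi$ of $\PP(V)$ satisfies
\[
 \xi^r=c'\gamma\,\xi^{r-K},\qquad c'\in\Q^\times.
\]

Choose an integer $a>0$ such that $A=\xi+aH$ is ample, and put
$\omega=H^K\xi^{r-1}v\neq0$. We have $H\xi^r=0$, $H^{K+1}v=0$ and
$\xi^{K+r-1}v=c'\mu\omega$. Consequently $A^{K+r}v=0$, and
\[
 A^{K+r-1}v=\left(\binom{K+r-1}{K}a^K+c'\mu\right)\omega,\qquad
 HA^{K+r-2}v=\binom{K+r-2}{K-1}a^{K-1}\omega.
\]
Let $Z\subset\PP(V)$ be a general intersection of $K+r-2$ very ample
divisors proportional to $A$. It has dimension $2e+1$. By weak
Lefschetz, on $Z$ we have $v\neq0$, $A^2v=0$ and $(A+H)v=\lambda Av$,
with $\lambda\in\Q(\mu)\setminus\Q$. This contradicts
Lemma~\ref{lem:ratio}.
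\end{proof}

\subsection*{An ordered field of coefficients}
An ample class $L$ on a variety of dimension $m$ defines an action of
$\mathfrak{sl}_2$. Its lowering operator $\Lambda$ is normalized so
that $[L,\Lambda]$ acts on $H^j$ by the \emph{weight} $j-m$. The Weyl
element $w\in\mathrm{SL}_2$ acts by
\[
 w\Bigl(\frac{L^jy}{j!}\Bigr)=(-1)^j\frac{L^{k-j}y}{(k-j)!},
 \qquad y\in H^{m-k}\text{ primitive}.
\]
On even cohomology, define a symmetric form by declaring different
degrees orthogonal and setting
\begin{equation}\label{eq:form}
 \langle\alpha,\beta\rangle=(-1)^i\int\alpha\cdot w\beta,
 \qquad\alpha,\beta\in H^{2i}.
\end{equation}
The Lefschetz decomposition is orthogonal, $w$ is an isometry, and
$\Lambda$ is the adjoint of $L$. For primitive $y$ of degree $2e=m-k$,
the number $\langle L^jy,L^jy\rangle$, $0\leq j\leq k$, is a positive
rational multiple of $(-1)^e\int L^ky^2$. We polarize products by the
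sum of the polarizations. Then $w$ acts diagonally, so
\eqref{eq:form} is multiplicative under exterior products.

The operator $\Lambda$ is not known to preserve algebraic classes. We
therefore enlarge them, in the spirit of Andr\'e's motivated cycles
\cite{And}.

\begin{definition}[Denominators]
A \emph{denominator} is a homogeneous algebraic class $s$ on a
polarized variety with $Ls=0$ and $\langle s,s\rangle\in\Q_{>0}$. Let
$M^i(X)$ be the set of $\alpha\in H^{2i}(X)$ such that
$\alpha\otimes s$ is algebraic for some denominator $s$.
\end{definition}

An exterior product of denominators is a denominator. Hence
$M(X)=\bigoplus_iM^i(X)$ is a ring containing the algebraic classes,
and these rings are preserved by pullbacks and Gysin maps.

\begin{lemma}[Cramer's rule]\label{lem:cramer}
For every ample class on $X$, the inverses of the hard Lefschetz maps
preserve $M(X)$. So do the Lefschetz decomposition, $\Lambda$ and $w$.
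\end{lemma}

\begin{proof}
Assume that $m=\dim X>0$. Put $U=\bigoplus_{2i>m}H^{2i}(X)$, with dual
$U^\vee=\bigoplus_{2i<m}H^{2i}(X)$, and choose a homogeneous basis
$u_1,\dots,u_b$ of $U$. Let $\theta:U^\vee\to U$ be the sum of the hard
Lefschetz maps. By (3), the tensors
$\theta=\sum\theta_{ij}u_i\otimes u_j$ and
$\iota=\sum u_i^\vee\otimes u_i$ are algebraic on $X^2$. Alternating
$\theta^{\otimes b}$ in its first factors and in its second factors
shows that
\[
 s=\det(\theta_{ij})\,(u_1\wedge\dots\wedge u_b)^{\otimes2}
\]
is algebraic on $X^{2b}$. Since $L$ acts nilpotently on $U$, we have
$Ls=0$. Moreover,
\[
 \langle s,s\rangle
 =\bigl(b!\,\det(\theta_{ij})\det(\langle u_i,u_j\rangle)\bigr)^2.
\]
Up to sign, the product of the two determinants is the determinant of
$\theta w$ on $U$. This operator acts on each Lefschetz summand by a
nonzero rational number. Thus $s$ is a denominator.

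Now alternate $\iota\otimes\iota\otimes\theta^{\otimes(b-1)}$ in two
groups of $b$ factors from $U$, with one factor from a copy of $\iota$
in each group. The cofactor formula shows that the result is a nonzero
rational multiple of $\theta^{-1}\otimes s$. Hence
$\theta^{-1}\in M(X^2)$, and this correspondence preserves $M(X)$. The
primitive components of a class are obtained recursively from $L$ and
$\theta^{-1}$, which proves the remaining assertions.
\end{proof}

\begin{proposition}[Hodge--Riemann relations over an ordered field]
\label{prop:ordered}
There are a real closed field $\mathbf R$ and a ring homomorphism
$M(\pt)\to\mathbf R$ with the following property. Let $\NN(X)$ be the
quotient of $M(X)\otimes_{M(\pt)}\mathbf R$ by the kernel of the
Poincar\'e pairing. Then $\NN(X)$ is a finite-dimensional graded
algebra, and \eqref{eq:form} is positive definite on it for every ample
class.

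Pullbacks, Gysin maps and the $\mathfrak{sl}_2$-actions descend to
these algebras. If $Z\subset X$ is a smooth ample divisor, then
$\NN^i(X)\to\NN^i(Z)$ is surjective for $2i<\dim Z$.
\end{proposition}

\begin{proof}
Let $\mathcal T\subset M(\pt)$ be the set of finite sums of numbers
$\langle\alpha,\alpha\rangle$, where $\alpha\in M(X)$ and $X$ is any
polarized variety. It contains the squares and is closed under sums
and products. We claim that $-1\notin\mathcal T$.

Suppose otherwise. Apply Lemma~\ref{lem:cramer} and clear denominators.
This gives a relation
\[
 \sum_jc_j\frac{\langle\gamma_j,\gamma_j\rangle}
 {\langle\pt_j,\pt_j\rangle}=-1,\qquad c_j\in\Q_{>0},
\]
where $\gamma_j$ is a homogeneous algebraic class on $X_j$ annihilated
by the polarization. Here $\pt_j$ is the point class, whose squared
norm is a positive rational number. The class $h_1-h_2$ on
$\PP^1\times\PP^1$ has squared norm $2$. By taking exterior products
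with it, we may assume that all the $\gamma_j$ are classes of cycles of
the same dimension $e\geq1$. Each $c_j$ is a sum of rational squares,
so after repeating and rescaling terms we may assume that $c_j=1$. On
$Y=\PP^1\times\prod_jX_j$, consider
\[
 \gamma=\pt\otimes\sum_j
 \pt_1\otimes\dots\otimes\pt_{j-1}\otimes\gamma_j\otimes\pt_{j+1}
 \otimes\cdots.
\]
The summands are orthogonal, so $\langle\gamma,\gamma\rangle$ is a
negative rational number. Since $L\gamma=0$, we have $\gamma=L^ky$ with
$y$ primitive of degree $2e$. The factor $\PP^1$ ensures that $k\geq1$.
This contradicts Lemma~\ref{lem:sign} and proves the claim.

Thus $\mathcal T$ is a proper preordering. Every proper preordering of
a ring is contained in a prime cone \cite[Section~4.3]{BCR}.
Equivalently, there is a homomorphism to a real closed field
$\mathbf R$ which is nonnegative on $\mathcal T$. The form
\eqref{eq:form} is then positive semidefinite on $M(X)\otimes\mathbf R$.
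Its kernel is that of the Poincar\'e pairing, since $w$ is invertible.
Gram determinants of size greater than $\dim H^*(X)$ vanish, so
$\NN(X)$ is finite-dimensional.

The listed operators descend because their Poincar\'e transposes also
preserve the rings $M(X)$. Finally, let $\iota:Z\to X$ have class $A$,
and let $m=\dim X$. For $2i<m-1$, the inverse of $\iota^*$ on $H^{2i}$
is $(A^{m-2i})^{-1}A^{m-2i-1}\iota_*$. By Lemma~\ref{lem:cramer}, it
maps $M^i(Z)$ into $M^i(X)$.
\end{proof}

\subsection*{Uniform bounds for multiplication}
In the next section the polarization will degenerate. We need
estimates for the norm $\|\alpha\|=\langle\alpha,\alpha\rangle^{1/2}$
which do not depend on it.

\begin{lemma}[Bounded multiplication]\label{lem:bound}
Let $X$ have dimension $m\geq2$, and let $L$ be ample. There is a
rational constant $C$, depending only on $m$, such that:
\begin{enumerate}
\item[(a)] if $L+A$ and $L-A$ are ample, then $\|A\eta\|\leq C\|\eta\|$
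for all $\eta\in\NN(X)$;
\item[(b)] if $B$ and $L-B$ are nef, then
$\|B\|^2\leq C\int BL^{m-1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
All bounds below depend only on $m$. The operators $L$, $\Lambda$ and
the inverses of the hard Lefschetz maps are bounded. Also, $\|\eta\|$
is the norm of the functional $\eta'\mapsto\int\eta\eta'$.

For (b), write $B=uL+B_0$, where $B_0$ is primitive and
$u=\int BL^{m-1}/\int L^m\in[0,1]$. Then
$-\int B_0^2L^{m-2}=u^2\int L^m-\int B^2L^{m-2}\leq u^2\int L^m$.
Hence $\|B\|^2\leq Cu^2\int L^m$, which suffices.

For (a), by duality it is enough to treat $\NN^i(X)$ with
$k=m-2i\geq1$. We use induction on $i$, so that $A$ is bounded on
$\NN^{i-1}(X)$. For a product $\Omega$ of $k$ ample classes, put
$q(\eta,\eta')=(-1)^i\int\Omega\eta\eta'$. We first note that
\begin{equation}\label{eq:mixed}
 q\bigl(\eta,L\NN^{i-1}(X)\bigr)=0
 \quad\Longrightarrow\quad q(\eta,\eta)\geq0.
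\end{equation}
This is clear for $i=0$. Otherwise, restrict to a general complete
intersection $Z$ of class proportional to $\Omega$. The map
$\NN^{i-1}(X)\to\NN^{i-1}(Z)$ is onto, so $L\eta|_Z=0$, and
Proposition~\ref{prop:ordered} applies on $Z$.

Fix a small rational $u>0$. We use $\Omega=L^{k-1}(L\pm uA)$ and, if
$k\geq2$, $\Omega=L^{k-2}(L+uA)^2$. For
$\kappa,\kappa'\in\NN^{i-1}(X)$, the induction hypothesis gives
\[
 q(L\kappa,L\kappa')=(-1)^i\int L^{k+2}\kappa\kappa'
 +O(u)\|\kappa\|\|\kappa'\|.
\]
Thus $q$ is nondegenerate on $L\NN^{i-1}(X)$, with bounded inverse.
Subtracting the $q$-orthogonal projection to this space and using
\eqref{eq:mixed}, we obtain
\begin{equation}\label{eq:lower}
 q(\eta,\eta)\geq-C\sup_{\|\kappa\|\leq1}|q(\eta,L\kappa)|^2
 \qquad(\eta\in\NN^i(X)).
\end{equation}

Let $\|\eta\|\leq1$. For $\Omega=L^{k-1}(L\pm uA)$, the right-hand side
of \eqref{eq:lower} is bounded, since $A$ can be applied to $\kappa$.
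Using both signs gives $|\int L^{k-1}A\eta^2|\leq C$. By polarization,
$L^{k-1}A$ is bounded on $\NN^i(X)$. This settles the case $k=1$.

For $k\geq2$, write $A\eta=\theta+L\theta'$ with $\theta$ primitive.
Then $L^k\theta'=L^{k-1}A\eta$, so $\theta'$ is bounded. Take
$\Omega=L^{k-2}(L+uA)^2$. Now
$q(\eta,L\kappa)=\pm\int L^{k-1}(L+uA)\eta\cdot(L+uA)\kappa$ is bounded
for $\|\kappa\|\leq1$, whereas
\[
 q(\eta,\eta)=(-1)^i\int L^{k-2}\bigl(u\theta+L(\eta+u\theta')\bigr)^2
 =-(k-2)!\,u^2\|\theta\|^2+O(1).
\]
By \eqref{eq:lower}, $\theta$ is bounded. This completes the induction.
\end{proof}

\section{Local intersection numbers and the index theorem}
\label{sec:local}

We now define intersection numbers on a compact domain of a $p$-adic
variety. We first give a condition under which they count intersection
points, and then prove the index theorem.

\subsection*{Green functions and cutoffs}
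Let $K$ be a finite extension of $\Q_p$, and let $X$ be an integral
affine $K$-scheme of finite type and dimension $m$. Write $X^{\an}$ for
its Berkovich space. In this section and the next, $\log$ denotes the
real logarithm to base $p$.

A \emph{model} is an integral flat projective $\mathcal O_K$-scheme
whose generic fiber contains $X$ as a dense open set. The reduction map
from $X^{\an}$ to its special fiber reaches every closed point. A
$\Q$-Cartier divisor $\mathcal D$ on a model defines a \emph{Green
function} $G$ for $\mathcal D|_X$. Namely, $G(y)=-\log|\varphi(y)|$,
where $\varphi$ is a local equation at the reduction of $y$, and this
rule is extended $\Q$-linearly. If $\mathcal D$ is effective, then
$G(y)>0$ exactly when $y$ reduces into the support of $\mathcal D$.

Green functions form a $\Q$-vector space. It contains the rational
constants and the functions $\log|\varphi|$, $\varphi\in K(X)^\times$.
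Suppose that $G_1,G_2$ are Green functions for effective Cartier
divisors whose scheme-theoretic intersection is a Cartier divisor,
possibly empty. Then $\min\{G_1,G_2\}$ is a Green function for that
intersection. To see this, clear denominators and blow up the
fractional ideal $\mathcal O(-\mathcal D_1)+\mathcal O(-\mathcal D_2)$,
which is invertible on $X$. In particular, if $G$ is a Green function
for an effective Cartier divisor, then on a suitable model its positive
and negative parts $G^\pm$ come from effective divisors with disjoint
supports $|G^\pm|$.

A \emph{cutoff} is a bounded Green function $h$ for the zero divisor
which equals a negative constant outside a compact subset of
$X^{\an}$. Given Green functions $G_1,\dots,G_m$, choose a model
carrying them and $h^\pm$, and define
\[
 (G_1\cdots G_m)_h
 =\sum_{W\subset|h^+|}m_W\deg(\mathcal D_1\cdots\mathcal D_m\cdot W).
\]
Here $W$ runs over components of the special fiber, with multiplicities
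$m_W$. By the projection formula, this number is independent of the
model, and pullback by an alteration multiplies it by the degree. It is
symmetric and multilinear, and it vanishes if one factor is
$\log|\varphi|$. We extend it $\mathbb C$-linearly. For an
equidimensional scheme, we sum over its irreducible components with
their multiplicities. The next two results extend accordingly.

\begin{lemma}[Local B\'ezout formula]\label{lem:bezout}
Let $G_1,\dots,G_m\geq0$ be Green functions for effective Cartier
divisors $D_1,\dots,D_m$. Suppose that $\min_jG_j=0$ on a neighborhood
of $\{h=0\}$, and that $\bigcap_jD_j$ has finitely many points in
$\{h>0\}$. Then $(G_1\cdots G_m)_h$ is the number of these geometric
points, counted with intersection multiplicities.
\end{lemma}

\begin{proof}
By compactness, $\min_jG_j=0$ on $\{|h|\leq u\}$ for some rational
$u>0$. Choose a model which also carries $(h-u)^\pm$ and $(h+u)^\pm$,
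and on which the $\mathcal D_j$ are effective. Put
$Z=\bigcap_j|\mathcal D_j|$. A point of $X^{\an}$ reducing into $Z$
satisfies $|h|>u$. The special fiber of $Z$ is therefore covered by the
disjoint closed sets $|(h-u)^+|$ and $|(h+u)^-|$. Since $Z$ is proper
over a henselian ring, it splits accordingly as $Z^+\sqcup Z^-$.

A component $W$ meeting $Z^+$ is not contained in $|(h-u)^-|$. Thus
$h\geq u$ at the points reducing to its generic point, and
$W\subset|h^+|$. Likewise, a component meeting $Z^-$ is not contained
in $|h^+|$. The refined product $\mathcal D_1\cdots\mathcal D_m$ is a
one-cycle class on $Z$. Intersections with Cartier divisors commute,
so $(G_1\cdots G_m)_h$ is the degree of its $Z^+$-part on the special
fiber. This equals its degree on the generic fiber
\cite[Sections~2.4, 20.1 and~20.3]{Ful}. Since $h$ is negative near
infinity, the generic fiber of $Z^+$ lies in $X$ and consists of the
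points in the statement.
\end{proof}

\subsection*{The local index theorem}
We call $G$ \emph{flat at} $y\in X^{\an}$ if, for some
$\varphi\in K(X)^\times$, we have $G=-\log|\varphi|$ near $y$ wherever
both sides are defined. For a local index theorem in codimension one,
see Yuan and Zhang \cite{YZ}. We need the following result in the
middle dimension.

\begin{theorem}[Local index theorem]\label{thm:index}
Let $\dim X=2d\geq2$, and let $h$ be a cutoff. Let $\Theta$ be a complex
homogeneous polynomial of degree $d$ in finitely many Green functions
$G_j$. Suppose that, at each point of $\{h=0\}$, each monomial of
$\Theta$ has a flat factor. Then
\[
 (-1)^d(\Theta\overline\Theta)_h\geq0.
\]
\end{theorem}

\begin{proof}
By separating real and imaginary parts and approximating the
coefficients, we may assume that $\Theta$ is rational.

\emph{Choice of a model.}
Embed $X$ as a closed subscheme of an affine space so that all
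coordinates have absolute value less than one on the compact set
$\{h\geq0\}$. Its closure $\mathcal X_0$ in projective space is a
model. Every model is dominated by a blow-up of $\mathcal X_0$ with
center disjoint from $X$ \cite[Tag~081T]{Stacks}. Choose such a blow-up
$\mathcal X$ carrying $h^\pm$ and the $G_j$. It has an ample divisor
$\mathcal H$ with support disjoint from $X$, namely a large multiple of
the hyperplane at infinity minus the exceptional divisor. After taking
a multiple, we may assume that all $\mathcal H\pm\mathcal D_j$ are
ample.

By de Jong's theorem \cite[Theorem~6.5]{dJ}, there is an alteration
$\mathcal Y\to\mathcal X$ with $\mathcal Y$ projective and strictly
semistable over the integers of a finite extension of $K$. We may
assume that the components $Y_i$ of its special fiber are geometrically
irreducible. The valuation of $Y_i$ gives a point $y_i\in X^{\an}$.
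Pull all divisors back to $\mathcal Y$. Working over $\overline\F_p$,
define $\alpha=(\alpha_i)\in\bigoplus_i\NN^d(Y_i)$ by
\[
 \alpha_i=\Theta(\mathcal D_1,\mathcal D_2,\dots)|_{Y_i}
 \ \text{ if }h(y_i)>0,\qquad \alpha_i=0\ \text{ otherwise}.
\]
We must show that the rational number
$(-1)^d\int\alpha^2=(-1)^d\sum_i\int\alpha_i^2$ is nonnegative.

Suppose that $G_j=-\log|\varphi|$ near $y_i$. We claim that
$\mathcal O(\mathcal D_j)|_{Y_i}$ is trivial. Let $Z$ be a prime
divisor of $Y_i$, and let $\psi$ be a local equation of an integral
multiple of $\mathcal D_j-\dv\varphi$ at its generic point. Then
$\ord_{Y_i}\psi=0$. Choose regular parameters there, the first defining
$Y_i$. The monomial valuations with weights $(1,u)$ define points
tending to $y_i$ as $u\to0$. For small $u$, their value on $\psi$ is
$u\ord_Z(\psi|_{Y_i})$. This value vanishes by flatness, which proves
the claim.

Hence $\Theta(\mathcal D_1,\mathcal D_2,\dots)$ restricts to zero on
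$Y_i$ whenever $h(y_i)=0$. Components with $h(y_i)>0$ do not meet
components with $h(y_i)<0$. It follows that the $\alpha_i$ agree on all
double intersections. Moreover, a component with $h(y_i)>0$ maps to the
origin of $\mathcal X_0$, so it does not meet the horizontal part of
$\mathcal H$. Therefore
\begin{equation}\label{eq:vertical}
 \mathcal H\alpha=\Bigl(\sum_ic_iY_i\Bigr)\alpha
\end{equation}
for some integers $c_i$.

\emph{Harmonic projection.}
Let $L$ be an ample $\Q$-divisor on $\mathcal Y$. For a set $I$ of
indices, put $Y_I=\bigcap_{i\in I}Y_i$. Let
$V_j=\bigoplus_{\#I=j+1}\NN(Y_I)$, where we also sum over connected
components, and give it the inner product \eqref{eq:form}. Let
$\rho:V_j\to V_{j+1}$ be the alternating sum of restriction maps. Its
Poincar\'e transpose $\gamma:V_{j+1}\to V_j$ is an alternating sum of
Gysin maps; set $\gamma=0$ on $V_0$. Both maps commute with $L$ and
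raise the weight by one. We have $\rho^2=\gamma^2=0$. On $V_j$ with
$j\geq1$, the operator $\rho\gamma+\gamma\rho$ is multiplication by the
class of $\sum_iY_i$, which is zero. By \eqref{eq:form}, the adjoints
are
\[
 \rho^*=w^{-1}\gamma w,\qquad\gamma^*=-w^{-1}\rho w.
\]

Let $P_j$ be the space of homogeneous polynomials of degree $j$ in two
variables $a,b$. Make the monomials orthogonal, with
$\|a^kb^l\|^2=k!\,l!$, so that $a^*=\partial_a$ and $b^*=\partial_b$.
On $\bigoplus_jV_j\otimes P_j$, define
\[
 D=\rho\otimes a+\gamma\otimes\partial_b,\qquad
 D'=\gamma\otimes\partial_a-\rho\otimes b.
\]
Then
\[
 D^2=(\rho\gamma+\gamma\rho)\otimes a\partial_b=0,\qquad
 DD'+D'D=(\rho\gamma+\gamma\rho)\otimes(a\partial_a-b\partial_b)=0.
\]
For $j=0$ these identities hold because the second factors vanish.
Since $D'$ commutes with $L$ and has weight one, it is a highest-weight
vector of weight one for the adjoint action. Consequently
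$D^*=w^{-1}D'w=[\Lambda,D']$ and $[L,D^*]=D'$. The Laplacian
$DD^*+D^*D$ therefore commutes with $L$, and by adjunction with
$\Lambda$ and $w$. So does the orthogonal projection $\Pi$ onto its
kernel.

Since $\rho\alpha=0$, we have $D\alpha=D'\alpha=0$. As $w^2=1$ on
$V_0$, we also have $D^*w\alpha=0$. Thus
$\alpha-\Pi\alpha\in\operatorname{im}D$ is orthogonal to $w\alpha$, and
\[
 (-1)^d\int\alpha^2=\langle\alpha,w\alpha\rangle
 =\langle\Pi\alpha,w\Pi\alpha\rangle\geq-\|L\Pi\alpha\|^2.
\]
For the last inequality, note that $\Pi\alpha$ has weight zero. In that
weight, $w$ is the identity on $\ker L$, and $\|L\eta\|\geq\|\eta\|$ on
the orthogonal complement.

Put $\beta=(c_i\alpha_i)\in V_0$. The $i$th component of
$\gamma\rho\beta$ is $\sum_j(c_i-c_j)Y_j\alpha_i$. By
\eqref{eq:vertical}, it follows that
$\mathcal H\alpha=-\gamma\rho\beta=-D(\rho\beta\otimes b)$. Hence
$\Pi(\mathcal H\alpha)=0$, and
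\begin{equation}\label{eq:almost}
 (-1)^d\int\alpha^2\geq-\|(L-\mathcal H)\alpha\|^2.
\end{equation}

\emph{Degeneration of the polarization.}
The divisors $\mathcal H$ and $\mathcal H\pm\mathcal D_j$ are nef on
$\mathcal Y$. Fix an ample divisor $A$, and take
$L=\mathcal H+\varepsilon A$ with rational $0<\varepsilon<1$. Then
$L\pm\mathcal D_j$ is ample. By Lemma~\ref{lem:bound},
\[
 \|\varepsilon A\alpha_i\|^2\leq C\|\varepsilon A|_{Y_i}\|^2
 \leq C'\varepsilon\int_{Y_i}AL^{2d-1}\leq C''\varepsilon,
\]
with rational constants independent of $\varepsilon$. The left-hand
side of \eqref{eq:almost} is a fixed rational number, so it is
nonnegative.
\end{proof}

\section{Cyclic covers and the weighted estimate}\label{sec:cover}

This section proves Theorem~\ref{thm:weighted}. We first rewrite the
inequality as the positivity of a sum over lines. Next, we choose a
domain in the hypersurface whose boundary stays away from those lines.
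We then construct divisors on a cover which realize the sum as a
self-intersection number.

For $k\in\Z_p^d$, put
\[
 g(k)=\min\bigl\{R,\ \ord_{t=1}\overline F
 (t,t^{-a_1k_1},\dots,t^{-a_dk_d})\bigr\}.
\]
The weight in the theorem is $g(2\xi)$. The function $g$ depends only
on $k$ modulo $R$, because $t^R-1=(t-1)^R$ in characteristic $p$.
Averaging $f$ over residue classes modulo $R$ preserves the left-hand
side of the estimate and does not increase the right-hand side. We
therefore assume that $f$ is constant on these classes, and also that
$E\neq\varnothing$.

Choose a root of unity $\theta$ of order prime to $p$ whose reduction
is not in $\F_p$. We replace $F$ by $F+\theta(t^R-1)$, keeping the
function $g$. The new polynomial has two properties.
\begin{enumerate}
\item[(F1)] For every $k$, the reduction of
$F(t,t^{-a_1k_1},\dots,t^{-a_dk_d})$ has order exactly $g(k)$ at $t=1$.
\item[(F2)] The polynomial $F-\theta(t^R-1)$ vanishes to order at least
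three on $E$.
\end{enumerate}
Let $S\subset\mathbb G_m^n$ be the hypersurface $F=0$.

\subsection*{Lines and the Wigner sum}
For $k\in\Z^d$ and $\zeta\in\mu_{p^\infty}^d$, define the \emph{line}
\[
 \ell_{k,\zeta}=\{(t,x)\in\mathbb G_m^n:
 x_it^{a_ik_i}=\zeta_i\text{ for all }i\}.
\]
Let $F_{k,\zeta}(t)$ be the restriction of $F$ to it. By (F1) and
Weierstrass preparation, $F_{k,\zeta}$ has $g(k)\leq R$ zeros $t_j$ in
the disc $|t-1|<1$, and $|F_{k,\zeta}(t)|=\prod_j|t-t_j|$ there.

Write $\Log$ for the $p$-adic logarithm on this disc. Its zeros are the
points of $\mu_{p^\infty}$, and it is invariant under multiplication by
them. If $x$ has distance $u<1$ from $\mu_{p^\infty}$, its Newton
polygon gives
\[
 |\Log x|=\sigma(u),\qquad\sigma(u)=\max_{j\geq0}p^ju^{p^j}.
\]
Put $\tau=p^{-1/(p-1)}$, the distance between distinct $p$th roots of
unity. Then $\sigma(u)=u$ for $u\leq\tau$, and
$\sigma(u^p)=\sigma(u)/p$ for $u\geq\tau$.

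Let $\varpi$ be a uniformizer of $\Q_p(\mu_{pR},\theta)$; note that
$|\varpi|\geq\tau\geq|p|$. Choose $r\in p^{\Q}$, $r<1$, such that
\[
 r^R>|\varpi|,\qquad\sigma(r)>R^2/\tau,
\]
and such that no root of unity lies on $|t-1|=r$. The roots of unity in
$|t-1|\leq r$ form a group $\mu_J$, where $J\geq pR$ is a power of $p$.
Put $I=\{0,\dots,J-1\}$. From now on, $k$ ranges over $I^d+I^d$ and
$\zeta$ over $\mu_J^d$. After a small change of $r$, none of these
finitely many functions $F_{k,\zeta}$ vanishes on $|t-1|=r$. Then
\begin{equation}\label{eq:circle}
 |F_{k,\zeta}(t)|\geq r^R\qquad(|t-1|=r).
\end{equation}

Let $n_S(k,\zeta)$ be the number of zeros of $F_{k,\zeta}$ in
$|t-1|\leq r$, with multiplicity, and let
$n_E(k,\zeta)=\#(E\cap\ell_{k,\zeta})$. For a function $\phi(k,\zeta)$,
define
\[
 W(\phi)=J^{-2d}\sum_{b,b'\in I^d}f(b)\overline{f(b')}
 \sum_{\zeta\in\mu_J^d}\chi(\zeta^{b-b'})\,\phi(b+b',\zeta).
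\]

\begin{lemma}[The two marginals]\label{lem:marginals}
We have
\[
 W(n_E)=\sum_E|\E f|^2,\qquad
 W(n_S)=\int_{\Z_p^d}g(2\xi)|f(\xi)|^2\,d\xi.
\]
\end{lemma}

\begin{proof}
A point $(t,x)\in E$ lies on $\ell_{b+b',\zeta}$ for exactly one
$\zeta$, and then $\zeta^{b-b'}=x^{b-b'}t^{Q(b)-Q(b')}$. This gives the
first identity.

By orthogonality in $\zeta$, the second integral equals $W(g)$, where
$g$ is regarded as a function of $(k,\zeta)$. It remains to show that
$W(n_S-g)=0$. If $\zeta\in\mu_{pR}^d$, the Weierstrass polynomial of
$F_{k,\zeta}$ is congruent to $(t-1)^{g(k)}$ modulo $\varpi$. Its roots
satisfy $|t_j-1|^{g(k)}\leq|\varpi|<r^R$, so $n_S(k,\zeta)=g(k)$.

For arbitrary $\zeta$ and $k\equiv k'\pmod{pR}$, we have
\[
 |F_{k,\zeta}-F_{k',\zeta}|\leq\max\{r^{pR},|p|\}<r^R
\]
on the disc of radius $r$. By \eqref{eq:circle} and Rouch\'e's theorem,
$n_S(k,\zeta)=n_S(k',\zeta)$. Thus $f(b)(n_S-g)(b+b',\zeta)$ depends
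only on $b$ modulo $pR$. If $\zeta\notin\mu_{pR}^d$, its sum against
$\chi(\zeta^b)$ vanishes.
\end{proof}

Theorem~\ref{thm:weighted} is therefore reduced to the inequality
$W(n_S-n_E)\geq0$.

\subsection*{The boundary of the domain}
Let $\dist$ denote distance to $E$ in the supremum metric. The set
$\{\dist\leq r\}$ is the polydisc of radius $r$ about the identity. By
(F2), the points of $E$ give simple zeros of the $F_{k,\zeta}$. Choose
a small $\varepsilon\in p^{\Q}$ such that all their other zeros satisfy
$\dist>\varepsilon$. Define a function $\delta$ by
\[
 \delta=1/\varepsilon\ \text{ where }\dist\leq\varepsilon,\qquad
 \delta=R/\sigma(r)\ \text{ where }\dist\geq r,
\]
with $\log\delta$ affine in $\log\dist$ in between. Then $\log\delta$
is a bounded Green function for the zero divisor.

\begin{lemma}[Separation from the lines]\label{lem:separation}
Let $\varepsilon$ be sufficiently small. For every point of $S^{\an}$
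with $\dist\in\{\varepsilon,r\}$ and every $k$, there is an index $i$
such that
\begin{equation}\label{eq:separation}
 \delta^2|\Log t|<\tau<\delta\,|\Log(x_it^{a_ik_i})|.
\end{equation}
\end{lemma}

\begin{proof}
Suppose first that $\dist=r$. Then
$\delta^2|\Log t|\leq R^2/\sigma(r)<\tau$. Assume that each
$x_it^{a_ik_i}$ has distance less than $r^R$ from a root of unity
$\zeta_i$. Necessarily $\zeta_i\in\mu_J$, so $|\zeta_i-1|<r$. If
$|t-1|<r$, this gives $|x_i-1|<r$ for all $i$, contrary to $\dist=r$.
If $|t-1|=r$, then $|F(t,x)-F_{k,\zeta}(t)|<r^R$, and \eqref{eq:circle}
contradicts $F(t,x)=0$. Hence, for some $i$,
\[
 |\Log(x_it^{a_ik_i})|\geq\sigma(r^R)=\sigma(r)/R=1/\delta.
\]

Now suppose that the point has distance $\varepsilon$ from
$(t_0,x_0)\in E$. By (F2), $|t-t_0|\leq C\varepsilon^3$. Therefore
$|x_i-x_{0,i}|=\varepsilon$ for some $i$, and
$|\Log(x_it^{a_ik_i})|=\varepsilon=1/\delta$. Also
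$\delta^2|\Log t|\leq C\varepsilon<\tau$. Since $\tau<1$, the lemma
follows.
\end{proof}

In particular, $(n_S-n_E)(k,\zeta)$ is the length of the part of
$S\cap\ell_{k,\zeta}$ lying in $\{\varepsilon<\dist<r\}$.

\subsection*{The cover and its divisors}
For $1\leq i\leq d$ and $b\in I$, put $m_{i,b}=x_i^bt^{a_ib^2}$. Let
$\nu\geq J$ be a large power of $p$. By Hermite interpolation, there is
a unique polynomial $P_i(v)$ of degree less than $2J$, with
coefficients in $\Q[t^{\pm1},x_i^{\pm1}]$, such that
\begin{equation}\label{eq:hermite}
 P_i(b)=m_{i,b}^\nu,\qquad
 P_i'(b)=m_{i,b}^\nu\bigl((x_it^{2a_ib})^\nu-1\bigr)\qquad(b\in I).
\end{equation}
As $\nu\to\infty$, we have $(u^\nu-1)/\nu\to\Log u$ uniformly on
$|u-1|\leq r$. Passing to the limit in the interpolation data gives
\begin{equation}\label{eq:limit}
 \frac{m_{i,b}^{-\nu}P_i(v)-1}{\nu}
 =(v-b)\bigl(\Log x_i+a_i(v+b)\Log t+e_{i,b}\bigr).
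\end{equation}
Here $e_{i,b}$ is a polynomial in $v$ of degree less than $2J$, whose
coefficients are analytic on $\{\dist<1\}$ and tend uniformly to zero
on $\{\dist\leq r\}$. Fix $M\in p^{\Q}$ with $M>\max\{1,\sup\delta\}$.
Then fix $\nu$ so large that $\delta|e_{i,b}|<\tau$ whenever
$\dist\leq r$ and $|v|\leq M$.

Over $K=\Q_p(\mu_\nu,\theta)$, define
\[
 X=\{(t,x,v,z)\in S\times\mathbb A^d\times\mathbb A^d:
 z_i^\nu=P_i(v_i)\text{ for all }i\}.
\]
This affine scheme is finite and flat over $S\times\mathbb A^d$. It is
Cohen--Macaulay of dimension $2d$. Let $h$ be the truncation of
\[
 \min\Bigl\{\log\frac r{\dist},\ \log\frac{\dist}\varepsilon,\
 \log\frac M{|v_1|},\dots,\log\frac M{|v_d|}\Bigr\}
\]
to $[-u,u]$, where $u>0$ is rational and $p^ur<1$. Then $h$ is a
cutoff.

For $c\in\mu_J$, put $y_{i,b,c}=z_i/(cm_{i,b})$. The functions $v_i-b$
and $y_{i,b,c}-1$ do not vanish identically on any component of $X$.
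For the first this is clear. For the second, such vanishing would make
$P_i$ constant in $v$ over a component of $S$. By \eqref{eq:hermite} at
$b=0,1$, both $x_i$ and $t$ would then take finitely many values on
that hypersurface, which is impossible.

On the divisor $v_i=b$ we have $y_{i,b,c}^\nu=1$. Hence
\[
 B_{i,b,c}=\{v_i=b,\ y_{i,b,c}=1\}
\]
is open and closed in that divisor, and is itself a Cartier divisor.
Define the effective residual divisor
$B^*_{i,b,c}=\dv(y_{i,b,c}-1)-B_{i,b,c}$.

\begin{lemma}[Intersections of the divisors]\label{lem:meet}
Let $b,b'\in I^d$ and $c,c'\in\mu_J^d$. The $2d$ divisors
$B_{i,b_i,c_i}$ and $B^*_{i,b_i',c_i'}$ meet in finitely many points of
$\{h>0\}$, with total multiplicity
\[
 \sum_\zeta(n_S-n_E)(b+b',\zeta).
\]
The sum is over $\zeta\in\mu_J^d$ with $\zeta_i^{b_i-b_i'}=c_i'/c_i$
for all $i$.
\end{lemma}

\begin{proof}
The intersection of the $B_{i,b_i,c_i}$ is a copy of $S$, on which
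$h>0$ means $\varepsilon<\dist<r$. We compute the equation of the
$i$th residual divisor on it. Omit the index $i$, and put
$U=xt^{a(b+b')}$.

If $b\neq b'$, the equation is $cm_b=c'm_{b'}$, that is,
$U^{b-b'}=c'/c$. If $b=b'$ and $c\neq c'$, there is no intersection. If
$b=b'$ and $c=c'$, the function $(y-1)/(v-b)$ restricts to
\[
 \frac{P'(b)}{\nu m_b^\nu}=\frac{U^\nu-1}{\nu}.
\]
In all three cases, the solutions with $|U-1|\leq r$ are simple, and
they are exactly the $\zeta\in\mu_J$ with $\zeta^{b-b'}=c'/c$. The full
intersection in $\{h>0\}$ is thus the disjoint union of the
corresponding parts of the schemes $S\cap\ell_{b+b',\zeta}$. Since $X$
is Cohen--Macaulay, the multiplicities are their lengths.
\end{proof}

We use the following nonnegative Green functions for
$\dv(y_{i,b,c}-1)$, $B_{i,b,c}$ and $B^*_{i,b,c}$, respectively:
\[
 T_{i,b,c}=\log^+\frac\tau{|y_{i,b,c}-1|},\qquad
 G_{i,b,c}=\min\Bigl\{T_{i,b,c},\ \log^+\frac\delta{|v_i-b|}\Bigr\},
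 \qquad G^*_{i,b,c}=T_{i,b,c}-G_{i,b,c}.
\]
Fix a primitive $p$th root of unity $\omega$. Since $|\omega-1|=\tau$,
we have $\max\{\tau,|y-1|\}=\max\{\tau,|y-\omega|\}$ for every $y$.
Consequently,
\begin{equation}\label{eq:principal}
 T_{i,b,c}-T_{i,b,c\omega}
 =\log\left|\frac{y_{i,b,c}-\omega}{y_{i,b,c}-1}\right|.
\end{equation}

\begin{lemma}[Boundary behavior]\label{lem:boundary}
Fix a point of $\{h=0\}$ and $b,b'\in I^d$. There is an index $i$ such
that, for all $c,c'\in\mu_J$,
\[
 \min\{G_{i,b_i,c},\ G^*_{i,b_i',c'}\}=0
\]
near this point. If $b=b'$, then in addition
$G_{i,b_i,c}-G_{i,b_i,c\omega}$ is flat at this point for every $c$.
\end{lemma}

\begin{proof}
If $|v_i|=M$ for some $i$, then all $G_{i,b_i,c}$ vanish nearby, and
both assertions hold. Otherwise $\dist\in\{\varepsilon,r\}$. Choose $i$
from Lemma~\ref{lem:separation} with $k=b+b'$, and omit this index.
Work in a neighborhood on which \eqref{eq:separation} and
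$\delta|e_{b'}|<\tau$ hold.

At a point with $|v-b|\leq\delta$, we have
\[
 |\Log x+a(v+b')\Log t+e_{b'}|
 =\bigl|\Log(xt^{a(b+b')})+a(v-b)\Log t+e_{b'}\bigr|>\tau/\delta.
\]
Put $y'=y_{b',c'}$. If $|y'-1|\leq\tau$, the binomial theorem gives
$|(y'^\nu-1)/\nu|\leq|y'-1|$, because
$|\binom\nu j/\nu|\leq|j|^{-1}\leq\tau^{1-j}$. By \eqref{eq:limit}, we
obtain the implication
\begin{equation}\label{eq:implication}
 |v-b|\leq\delta,\ \ |y'-1|\leq\tau
 \quad\Longrightarrow\quad
 \frac{|v-b'|}\delta\leq\frac{|y'-1|}\tau,\ \ |v-b'|<\delta.
\end{equation}
Thus $G_{b',c'}=T_{b',c'}$, and $G^*_{b',c'}=0$, wherever
$|v-b|\leq\delta$. Elsewhere $G_{b,c}=0$. This proves the first
assertion.

Now let $b=b'$. If $|v-b|<\delta$ at the given point, then
$G_{b,c}=T_{b,c}$ nearby for every $c$, and \eqref{eq:principal} gives
flatness. If $|v-b|>\delta$, every $G_{b,c}$ vanishes nearby. If
$|v-b|=\delta$, then \eqref{eq:implication} forces $|y_{b,c}-1|>\tau$
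for every $c$, and again every $G_{b,c}$ vanishes nearby.
\end{proof}

\subsection*{The sign of the Wigner sum}
We can now combine the index theorem with the B\'ezout formula.

\begin{proof}[Proof of Theorem~\ref{thm:weighted}]
Define
\[
 \beta_{i,b}=\sum_{c\in\mu_J}\chi(c)^{-1}G_{i,b,c},\qquad
 \Theta=\sum_{b\in I^d}f(b)\prod_{i=1}^d\beta_{i,b_i}.
\]
Define $\beta^*_{i,b}$ and $\Theta^*$ in the same way, with $G^*$ in
place of $G$. We have $\chi(\omega)\neq1$ and
\[
 (1-\chi(\omega))\beta_{i,b}
 =\sum_c\chi(c)^{-1}(G_{i,b,c}-G_{i,b,c\omega}).
\]
Thus $\Theta$ is a polynomial in these differences. By
Lemma~\ref{lem:boundary}, it satisfies the hypothesis of
Theorem~\ref{thm:index}. The same identity for $T$, together with
\eqref{eq:principal}, shows that $\beta_{i,b}+\beta^*_{i,b}$ is a
combination of functions $\log|\varphi|$. We may therefore replace each
$\beta$ by $-\beta^*$ in an intersection number. This gives
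\[
 0\leq(-1)^d(\Theta\overline\Theta)_h=(\Theta\overline{\Theta^*})_h.
\]

Expand the right-hand side. By Lemma~\ref{lem:boundary}, each term
satisfies the boundary hypothesis of Lemma~\ref{lem:bezout}, and its
value is given by Lemma~\ref{lem:meet}. The term indexed by $b,b',c,c'$
has coefficient $f(b)\overline{f(b')}\prod_i\chi(c_i'/c_i)$. For fixed
$b,b',\zeta$, exactly $J^d$ pairs $(c,c')$ contribute, and for each of
them $\prod_i\chi(c_i'/c_i)=\chi(\zeta^{b-b'})$. Hence
\[
 (\Theta\overline{\Theta^*})_h=J^{3d}\,W(n_S-n_E).
\]
The theorem now follows from Lemma~\ref{lem:marginals}.
\end{proof}

\section{The polynomial method and the restriction theorems}
\label{sec:poly}

We finish by applying the weighted estimate to a polynomial of low
degree. We first treat bounded data and then use translation invariance
to pass to $L^s$. The form $Q$ is as in \eqref{eq:diag}. Constants may
depend on $n$, on the exponents, and on $A=\max_i|2a_i|^{-1}$, but not
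otherwise on $p$. For the sum of squares, $A\leq2$.

\subsection*{Bounded data}
The next lemma is an integrated form of Arsovski's discrete valuation
Schwartz--Zippel lemma \cite{Ars}. We include the proof because we need
a constant independent of $p$.

\begin{lemma}[Average order of vanishing]\label{lem:SZ}
Suppose that $\overline F\neq0$ has degree at most $D$ in each
variable. For every $\lambda\geq1$,
\[
 \int_{\Z_p^d}\min\{g_F,\lambda\}\leq CD\ln(2\lambda).
\]
\end{lemma}

\begin{proof}
Extend $\ord=\ord_{t=1}$ to an algebraic closure of $\F_p((t-1))$. For
$j\in\Z_p$, we have $\ord(t^j-1)=|j|^{-1}$. For any $\vartheta$ in this
field and any $u>0$, the set of $\xi_i$ with
$\ord(t^{-2a_i\xi_i}-\vartheta)\geq u$ therefore has diameter, and
hence measure, at most $A/u$. For integral $\vartheta$, it follows that
\begin{equation}\label{eq:energy}
 \int_{\Z_p}\min\{\ord(t^{-2a_i\xi_i}-\vartheta),\lambda\}\,d\xi_i
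 \leq1+A\ln\lambda.
\end{equation}

Substitute $x_j=t^{-2a_j\xi_j}$ in $\overline F$ for $j\leq i$, and let
$g_i$ be the least order of a coefficient of the resulting polynomial
in $x_{i+1},\dots,x_d$. Then $g_0\leq D$ and $g_d=g_F$. Fix
$\xi_1,\dots,\xi_{i-1}$ with $g_{i-1}<\infty$. Some monomial in
$x_{i+1},\dots,x_d$ has as its coefficient a polynomial in $x_i$ whose
coefficients have least order $g_{i-1}$. Factoring this polynomial and
using Gauss's lemma gives
\[
 g_i\leq g_{i-1}+\sum_\vartheta\ord(t^{-2a_i\xi_i}-\vartheta),
\]
where $\vartheta$ runs over its at most $D$ integral roots. By
\eqref{eq:energy}, we obtain
$\int\min\{g_i,\lambda\}\leq\int\min\{g_{i-1},\lambda\}
+D(1+A\ln\lambda)$. Summing over $i$ proves the lemma.
\end{proof}

\begin{proposition}[Mass on a finite set]\label{prop:mass}
For every nonempty finite set $E\subset\mu_{p^\infty}^n$,
\[
 \sum_E|\E f|^2\leq C(\#E)^{1/n}\ln(2\#E)\,\|f\|_\infty^2.
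\]
\end{proposition}

\begin{proof}
Assume that $\|f\|_\infty=1$, put $\lambda=\#E$, and choose $R$ with
$E\subset\mu_R^n$. Vanishing to order three on $E$ imposes
$\binom{n+2}2\lambda$ linear conditions. There is therefore a nonzero
such polynomial $F$ over $\Q_p(\mu_R)$ of degree at most
$D\leq C\lambda^{1/n}$ in each variable. Rescale it so that it is
integral and $\overline F\neq0$.

Write $f=f_1+f_2$, where $f_1=f\mathbf 1_{\{g_F<\lambda\}}$.
Theorem~\ref{thm:weighted} gives
$\sum_E|\E f_1|^2\leq\int\min\{g_F,\lambda\}$. Also $|\E f_2|^2$ is
pointwise at most the measure of $\{g_F\geq\lambda\}$, so its sum over
$E$ obeys the same bound. Now apply Lemma~\ref{lem:SZ}.
\end{proof}

Put $q_0=2n/(n-1)$. When $\|f\|_\infty\leq1$, the proposition bounds
the $j$th largest value of $|\E f|$ by $Cj^{-1/q_0}(\ln2j)^{1/2}$.
Hence, for every power $R$ of $p$,
\begin{equation}\label{eq:bounded}
 \|\E f\|_{\ell^q(\mu_R^n)}\leq C\|f\|_\infty\quad(q>q_0),\qquad
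 \|\E f\|_{\ell^{q_0}(\mu_R^n)}\leq C\ln(2R)\|f\|_\infty.
\end{equation}

\subsection*{General data}
The following lemma takes the place of the factorization argument used
by Bourgain \cite{Bou} over $\mathbb R$. We give $(\Z/R\Z)^d$ its
probability Haar measure.

\begin{lemma}[Data with small support]\label{lem:support}
Let $2\leq q<\infty$. Suppose that
$\|\E f\|_{\ell^q(\mu_R^n)}\leq B\|f\|_\infty$ for all functions $f$ on
$(\Z/R\Z)^d$. If $|f|\leq1$ and the support of $f$ has measure at most
$\alpha$, then $\|\E f\|_{\ell^q(\mu_R^n)}\leq C_qB\alpha^{1/q}$.
\end{lemma}

\begin{proof}
Let $\Phi(\alpha)$ be the supremum of the norms in the conclusion.
Translating $f$ changes $|\E f|$ by a shear of $\mu_R^n$, so it
preserves the norm. Suppose that the support of $f$ has measure exactly
$\alpha>0$. By averaging, any set of measure at most $1/2$ meets some
translate of this support in measure at most $\alpha/2$. We can
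therefore choose successively $m\geq1/(2\alpha)$ translates of $f$,
each of whose supports meets the union of the preceding supports in
measure at most $\alpha/2$.

Let $f_j$ be the $j$th translate with this overlap removed. The $f_j$
have disjoint supports. Since $q\geq2$, averaging over signs gives
\[
 \sum_j\|\E f_j\|_q^q
 \leq\mathbb E\Bigl\|\sum_j\pm\E f_j\Bigr\|_q^q\leq B^q.
\]
Some $j$ thus satisfies $\|\E f_j\|_q\leq B(2\alpha)^{1/q}$. It follows
that $\Phi(\alpha)\leq B(2\alpha)^{1/q}+\Phi(\alpha/2)$. Since
$\Phi(\alpha)=0$ for $\alpha<R^{-d}$, iteration proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:padic}]
Every square class of $\Q_p^\times$ contains an integer. After an
invertible linear substitution mapping $\Z_p^d$ into itself and a
dilation in $t$, we may thus assume \eqref{eq:diag}. Let $q_0<q<s$, and
let $f$ be a function on $(\Z/R\Z)^d$ with $\|f\|_s=1$. Decompose it
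into the part where $|f|\leq1$ and the parts where
$2^j<|f|\leq2^{j+1}$, $j\geq0$. By \eqref{eq:bounded} and
Lemma~\ref{lem:support},
\[
 \|\E f\|_{\ell^q(\mu_R^n)}\leq C+C\sum_{j\geq0}2^{j(1-s/q)}\leq C'.
\]
A general $f$ may be averaged modulo $R$ without changing $\E f$ on
$\mu_R^n$. Letting $R\to\infty$ proves the theorem for $q_0<q<s$.
Interpolation with $\|\E f\|_\infty\leq\|f\|_1$ gives the stated range,
because the line $q=(n+1)s'/(n-1)$ joins the points
$(1/s,1/q)=(1,0)$ and $(1/q_0,1/q_0)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:modN}]
First let $N=R$ be a prime power. If $\|f\|_{q_0}=1$, then
$|f|\leq R^d$, so the preceding decomposition has $O(\ln2R)$ parts. By
\eqref{eq:bounded} and Lemma~\ref{lem:support}, the operator norm at
the exponent $q_0$ is at most $C_n(\ln2R)^2$.

For general $N$, the Chinese remainder theorem identifies the operator,
up to a permutation of the points $(t,x)$, with the tensor product of
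the operators for the prime powers $R$ exactly dividing $N$. Norms from
$L^{q_0}$ to $L^{q_0}$ multiply under tensor products. Finally,
\[
 \prod_{R\,\|\,N}C_n(\ln2R)^2\leq C_{n,\varepsilon}N^\varepsilon,
\]
because $C_n(\ln2R)^2\leq R^\varepsilon$ for all but finitely many $R$.
\end{proof}

\begin{remark}[Sharpness and scope]\label{rem:sharp}
For $f=1$ and large $|t|$, the evaluation of Gauss sums gives
$|\E f(t,x)|\asymp|t|^{-d/2}$ on a set of $x$ of measure comparable to
$|t|^d$. Thus $q>2n/(n-1)$ is necessary in Theorem~\ref{thm:padic}, and
the factor $N^\varepsilon$ in Theorem~\ref{thm:modN} cannot be replaced
by a constant. The indicator functions of the balls $p^j\Z_p^d$ show
that $q\geq(n+1)s'/(n-1)$ is also necessary; compare
\cite[Section~2]{HW}. The diagonal range in Theorem~\ref{thm:padic} is
therefore exact. Our argument does not decide the off-diagonal
estimates on the line $q=(n+1)s'/(n-1)$.
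\end{remark}

\begin{thebibliography}{BGNO24}

\bibitem[And96]{And} Y.~Andr\'e, \emph{Pour une th\'eorie
inconditionnelle des motifs}, Publ. Math. IH\'ES \textbf{83} (1996).

\bibitem[Ars24]{Ars} B.~Arsovski, \emph{The $p$-adic Kakeya
conjecture}, J. Amer. Math. Soc. \textbf{37} (2024).

\bibitem[BCR98]{BCR} J.~Bochnak, M.~Coste, and M.-F.~Roy, \emph{Real
algebraic geometry}, Springer, 1998.

\bibitem[BGNO24]{BGNO} J.~Bennett, S.~Guti\'errez, S.~Nakamura, and
I.~Oliveira, \emph{A phase-space approach to weighted Fourier extension
inequalities}, preprint, 2024.

\bibitem[BGS97]{BGS} S.~Bloch, H.~Gillet, and C.~Soul\'e,
\emph{Algebraic cycles on degenerate fibers}, Arithmetic geometry
(Cortona, 1994), Cambridge Univ. Press, 1997.

\bibitem[Bou91]{Bou} J.~Bourgain, \emph{Besicovitch type maximal
operators and applications to Fourier analysis}, Geom. Funct. Anal.
\textbf{1} (1991).

\bibitem[Chu26]{Chung} P.-H.~Chung, \emph{The sharp Fourier extension
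estimate for the sphere}, arXiv:2611.11060.

\bibitem[Del80]{Del} P.~Deligne, \emph{La conjecture de Weil. II},
Publ. Math. IH\'ES \textbf{52} (1980).

\bibitem[Dha22]{DharMax} M.~Dhar, \emph{Maximal and
$(m,\epsilon)$-Kakeya bounds over $\Z/N\Z$ for general $N$}, preprint,
2022.

\bibitem[Dha24]{DharSet} M.~Dhar, \emph{The Kakeya set conjecture on
$\Z/N\Z$ for general $N$}, Adv. Comb. (2024).

\bibitem[dJ96]{dJ} A.~J.~de Jong, \emph{Smoothness, semi-stability and
alterations}, Publ. Math. IH\'ES \textbf{83} (1996).

\bibitem[Ful98]{Ful} W.~Fulton, \emph{Intersection theory}, second
edition, Springer, 1998.

\bibitem[GN90]{GN} F.~Guill\'en and V.~Navarro Aznar, \emph{Sur le
th\'eor\`eme local des cycles invariants}, Duke Math. J. \textbf{61}
(1990).

\bibitem[HW18]{HW} J.~Hickman and J.~Wright, \emph{The Fourier
restriction and Kakeya problems over rings of integers modulo $N$},
Discrete Anal. (2018), Paper No.~11.

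\bibitem[KM74]{KM} N.~M.~Katz and W.~Messing, \emph{Some consequences
of the Riemann hypothesis for varieties over finite fields}, Invent.
Math. \textbf{23} (1974).

\bibitem[Lew26]{Lew} M.~Lewko, \emph{A Szemer\'edi--Trotter theorem in
arbitrary fields}, arXiv:2609.27023.

\bibitem[Lou26]{Lou} Y.~Lou, \emph{$p$-adic curved Kakeya sets,
projection theorem and covering numbers}, arXiv:2609.22485.

\bibitem[MT04]{MT} G.~Mockenhaupt and T.~Tao, \emph{Restriction and
Kakeya phenomena for finite fields}, Duke Math. J. \textbf{121} (2004).

\bibitem[Ope26]{OAI} OpenAI, \emph{Elliptic capacity propagation and
Fourier restriction to the sphere}, preprint, 2026,
\texttt{github.com/openai/math}.

\bibitem[Sai88]{Sai} M.~Saito, \emph{Modules de Hodge polarisables},
Publ. Res. Inst. Math. Sci. \textbf{24} (1988).

\bibitem[Sta]{Stacks} The Stacks Project Authors, \emph{The Stacks
project}, \texttt{stacks.math.columbia.edu}.

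\bibitem[YZ17]{YZ} X.~Yuan and S.-W.~Zhang, \emph{The arithmetic Hodge
index theorem for adelic line bundles}, Math. Ann. \textbf{367} (2017).

\bibitem[Zha20]{Zha} S.-W.~Zhang, \emph{Standard conjectures and height
pairings}, arXiv:2009.07089.

\end{thebibliography}

\end{document}
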